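# Noncommutative theta divisors characterize Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complex abelian variety $A$ has a standard smooth noncommutative thickening $A^{NC}$ in the sense of Kapranov. We prove that a principally polarized abelian variety is a product of Jacobians if and only if its theta divisor extends to $A^{NC}$. More generally, we determine the classes of all divisors, and the Chern characters of all complexes, that extend. The key result is that if a complex extends, then a direct sum of copies of its Fourier–Mukai transform deforms to a complex with support of dimension at most one. We also show that the deformation cannot be omitted.

## 1. Introduction

We work over $\mathbb C$.

### Background

Kapranov [K] introduced NC-smooth thickenings of smooth varieties and proved that they exist and are unique in the affine case. Cortiñas [C] described their local rings as quantizations of Poisson envelopes. These results settle the local structure. They leave open the global question of what a thickening knows about the underlying variety.

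Polishchuk and Tu [PT] constructed a *standard* thickening $A^{NC}=(A,\mathcal O^{NC})$ of every abelian variety $A$, recalled in §2. It depends only on $A$, and for a Jacobian it agrees with Kapranov's noncommutative moduli space of line bundles.

We say that $F\in D^b(A)$ **extends** if there is a bounded above complex $\widetilde F$ of right $\mathcal O^{NC}$-modules with
$$\widetilde F\otimes^{\mathbf L}_{\mathcal O^{NC}}\mathcal O_A\cong F.$$
No finiteness is required of $\widetilde F$. The extensions that we construct will nevertheless be bounded complexes of locally free modules of finite rank.

Ample line bundles do not extend when $\dim A\ge2$, so divisors have to be extended as determinants. An **NC-divisor** is a map $s:\mathcal V_1\to\mathcal V_0$ of locally free right $\mathcal O^{NC}$-modules of the same finite rank whose abelianization has nonzero determinant. Its *class* is the class of the divisor $\{\det s_{ab}=0\}$.

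The previously known results are the following.

* Kapranov [K] computed the first-order obstruction to extending a vector bundle.
* Polishchuk and Tu [PT] determined which line bundles extend to $A^{NC}$. They also showed that Fourier–Mukai transforms of sheaves on curves in the dual abelian variety extend.
* Polishchuk [P] showed that the theta divisor of a Jacobian extends in a suitable sense. He proposed converse statements, Conjectures A and B of [P], and showed that the second implies the first.

In our language the two questions are:

**(A)** Does extendability of the theta divisor characterize Jacobians?

**(B)** If $F$ extends, must its Fourier–Mukai transform have support of dimension at most one?

It is shown in [P] that (B) fails if $F$ is only required to extend to first order. The wording of (A) and (B) is our own paraphrase and may differ in detail from [P]. No proof below depends on [P].

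### Results

The answer to (A) is yes. This gives a solution of the Schottky problem in terms of noncommutative geometry.

**Theorem 1.** *For a principally polarized abelian variety $(A,\theta)$ the following are equivalent.*

* (a) *$(A,\theta)$ is a product of Jacobians of smooth curves.*
* (b) *$\theta$ is the class of an NC-divisor.*
* (c) *Some coherent torsion sheaf $F$ with $c_1(F)=\theta$ extends.*

*In particular, if the theta divisor is irreducible and carries a rank one sheaf that extends, then $(A,\theta)$ is a Jacobian.*

Let $A$ be any abelian variety of dimension $g$. Let $Y=\operatorname{Pic}^0(A)$, let $\mathcal P$ be the Poincaré bundle, and let $\Phi:D^b(A)\to D^b(Y)$ be the Fourier–Mukai transform [Mu]. It induces isomorphisms $\phi:H^{2p}(A,\mathbb Z)\to H^{2g-2p}(Y,\mathbb Z)$ compatible with Chern characters. For $\xi\in NS(A)$ define the curve class
$$\xi^\vee=(-1)^{g-1}\phi(\xi)\in H^{2g-2}(Y,\mathbb Z).$$
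If $\theta$ is a principal polarization, used to identify $Y$ with $A$, then $\theta^\vee=\theta^{g-1}/(g-1)!$ [B].

**Theorem 2.** *Let $A$ be an abelian variety.*

(1) *For $\xi\in NS(A)$ the following are equivalent.*

* (a) *$\xi^\vee$ is the class of an effective $1$-cycle on $Y$.*
* (b) *$\xi$ is the class of an NC-divisor.*
* (c) *$\xi=c_1(F)$ for a coherent torsion sheaf $F$ that extends.*

(2) *The Chern characters of the complexes that extend are exactly the classes $n+\xi$, where $n\in\mathbb Z$, $\xi\in NS(A)$, and $\xi^\vee$ is the class of an algebraic $1$-cycle with integer coefficients.*

Thus $A^{NC}$ detects the failure of the integral Hodge conjecture for curves on $Y$. For example, on a very general principally polarized abelian variety of dimension at least $4$, every curve class is an even multiple of $\theta^\vee$ [EGS, Theorem 1.1]. So on such a variety every complex that extends has $c_1\in2\mathbb Z\theta$.

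Both theorems follow from the next one, which says that (B) holds after taking a direct sum and deforming.

**Theorem 3.** *Suppose that $F\in D^b(A)$ extends. Then there are an integer $N\geq1$, a commutative power series ring $\Lambda$ over $\mathbb C$ with fraction field $K$, and a perfect complex $\mathcal E$ on $Y_\Lambda$ with closed fibre $\Phi(F)^{\oplus N}$, with the following properties.*

* (i) *Every cohomology sheaf $H^q$ of the generic fibre $\mathcal E_K$ has support of dimension at most one.*
* (ii) *For every $q$ there is a coherent sheaf $G^q$ on $Y$, with support of dimension at most one, such that $\chi(H^q\otimes L)=N\chi(G^q\otimes L)$ for all line bundles $L$ on $Y$.*

Without the deformation, the answer to (B) is no.

**Theorem 4.** *A slope-stable vector bundle $F$ on a polarized abelian surface extends if and only if $\operatorname{ch}_2(F)=0$, and it then extends to a locally free $\mathcal O^{NC}$-module. There are such bundles for which $\Phi(F)$ is supported on all of $Y$.*

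### Method

An extension of $F$ gives a deformation of $\Phi(F)$ over the ring of noncommutative power series. We substitute generic $N\times N$ matrices for the variables. A noetherian argument shows that, for suitable $N$, passing from $N$ to $3N$ does not increase the normalized rank of any differential. Triangular $3\times3$ matrices then force $H^2(Y,\mathcal O_Y)$ to act by zero on each cohomology sheaf separately, which gives (i).

To divide by $N$ in (ii), we place the generic matrices in a division algebra whose valuation has a commutative residue field, and take a flat limit.

## 2. The standard thickening

Put $T=\mathbb C\langle\!\langle x_1,\dots,x_g\rangle\!\rangle$, with maximal ideal $\mathfrak m$, and $T_n=T/\mathfrak m^n$. Let $\delta_i$ be the continuous derivation of $T$ with $\delta_i(x_i)=1$ and $\delta_i(x_j)=0$ for $j\ne i$. Let $\partial_1,\dots,\partial_g$ be a basis of invariant vector fields on $A$, and put $\mathcal T=\varprojlim\mathcal O_A\otimes T_n$. The standard thickening is
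$$\mathcal O^{NC}=\{f\in\mathcal T:\ \partial_if=\delta_if\text{ for all }i\},$$
and its abelianization map takes the constant term. This is the construction of [PT, §2.3] for the invariant connection, after the substitution $x_i\mapsto-x_i$.

The next two lemmas are Fedosov-type arguments as in [PT]. They are needed only for the existence statements.

Let $U=\bigoplus U_n\subset\mathbb C\langle x\rangle$ be the unital subalgebra generated by iterated commutators of the $x_i$ of length at least $2$. The *order* of a series is the lowest degree occurring in it, and its *leading term* is its component of that degree.

**Lemma 2.1.** *Let $\mathfrak e$ be a vector space with commuting endomorphisms $\nabla_1,\dots,\nabla_g$. On $\mathfrak e\langle\!\langle x\rangle\!\rangle$ put $D_i=\nabla_i-\delta_i$.*

* (a) *If $w_1,\dots,w_g$ have order $\ge n$ and $D_iw_j=D_jw_i$, then there is $\eta$ of order $\ge n+1$ with $D_i\eta=w_i$ for all $i$.*
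* (b) *The leading terms of the series killed by all $D_i$ are exactly the homogeneous elements of $\mathfrak e\otimes U$.*

*Proof.* By Poincaré–Birkhoff–Witt, the map $y^\alpha\otimes u\mapsto x_1^{\alpha_1}\cdots x_g^{\alpha_g}u$ is a graded linear isomorphism $\mathbb C[y]\otimes U\to\mathbb C\langle x\rangle$. Since $\delta_i$ kills $U$, it corresponds to $\partial/\partial y_i$. The operator $\Xi=\exp(\sum y_i\nabla_i)$ preserves leading terms, and $D_i=-\Xi\,\delta_i\,\Xi^{-1}$. Both claims now follow from the ordinary formal Poincaré lemma. ∎

**Lemma 2.2.** *Let $\mathcal W_n$, $n\geq1$, be an inverse system of coherent right $\mathcal O_A\otimes T_n$-modules. Suppose that $W=\mathcal W_1$ is a vector bundle and that multiplication induces exact sequences*
$$0\to W\otimes\mathfrak m^n/\mathfrak m^{n+1}\to\mathcal W_{n+1}\to\mathcal W_n\to0.$$
*Suppose that $\mathcal W=\varprojlim\mathcal W_n$ carries commuting $\mathbb C$-linear operators $D_i$ with*
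$$D_i(wf)=D_i(w)f+w\,(\partial_i-\delta_i)f\qquad(f\in\mathcal T).$$
*Then $\bigcap_i\ker D_i$ is a locally free $\mathcal O^{NC}$-module with abelianization $W$.*

*Proof.* On an affine open set where $W$ is free, a basis of $W$ lifts to a $\mathcal T$-basis $e$ of $\mathcal W$. Write $D_ie=e\omega_i$, and suppose that the matrices $\omega_i$ have order $\ge n$, where $n\geq0$. The relations $[D_i,D_j]=0$ show that their components of degree $n$ satisfy $\delta_i\omega_j^{(n)}=\delta_j\omega_i^{(n)}$.

By Lemma 2.1(a) with $\nabla=0$, there is a matrix $h$ of degree $n+1$ with $\delta_ih=\omega_i^{(n)}$. Replacing $e$ by $e(1+h)$ raises the order of the $\omega_i$ to at least $n+1$. In the limit we get a basis killed by all $D_i$. It is an $\mathcal O^{NC}$-basis of $\bigcap\ker D_i$. ∎

## 3. A complex over noncommutative power series

Choose very ample line bundles $L_1,\dots,L_r$ on $Y$ that span $NS(Y)_{\mathbb Q}$. For $\ell\in\mathbb Z^r$ write $L^\ell=\bigotimes L_j^{\ell_j}$, and put
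$$S=\bigoplus_{\ell\in\mathbb N^r}H^0(Y,L^\ell),\qquad S'=\operatorname{Sym}\bigoplus_jH^0(Y,L_j).$$
"Graded" will mean $\mathbb Z^r$-graded. We use the following standard facts about the embedding of $Y$ in a product of projective spaces. They also hold after extending the ground field.

* For a coherent sheaf $G$, each $\bigoplus_{\ell\in\mathbb N^r}H^q(G\otimes L^\ell)$ is a finite $S'$-module. In particular $S$ is finite over $S'$.
* Sheafification $M\mapsto M^\sim$ of graded $S$-modules is exact, and it sends $\bigoplus_{\ell\in\mathbb N^r}\mathbf R\Gamma(G\otimes L^\ell)$ to $G$.
* If $M$ is finitely generated, then $\dim M_\ell=\chi(M^\sim\otimes L^\ell)$ when all $\ell_j$ are large.

Let $\epsilon^2=0$. The automorphism $1+\epsilon\partial_i$ of $\mathcal O_A[\epsilon]$ is an infinitesimal translation. The Fourier–Mukai transform turns pullback by this translation into tensor product with a line bundle $\mathcal U_i$ on $Y[\epsilon]$ [Mu]. This line bundle is an extension
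$$0\to\mathcal O_Y\to\mathcal U_i\to\mathcal O_Y\to0.$$
The classes $u_1,\dots,u_g$ of these extensions form a basis of $H^1(Y,\mathcal O_Y)$.

**Proposition 3.1.** *Suppose that $F$ extends. There are finitely generated graded free $S$-modules $P^q$, zero for $q\gg0$, and elements*
$$d^q\in\operatorname{Hom}_S(P^q,P^{q+1})_0\otimes T,\qquad d^{q+1}d^q=0,$$
*with the following properties. For an algebra map $\psi:T\to B$, let $\mathsf E(\psi)$ denote the sheafification of the complex $(P\otimes B,\psi(d))$.*

* (a) *The complex $(P,d\bmod\mathfrak m)$ has bounded cohomology and sheafifies to $\Phi(F)$.*
* (b) *Let $\pi_n:T\to T_n$ be the projection, and define $\tau_{i,n}:T\to T_n[\epsilon]$ by $a\mapsto a+\epsilon\delta_ia$. Then*
$$\mathsf E(\tau_{i,n})\cong\mathsf E(\pi_n)\otimes_{\mathcal O_Y}\mathcal U_i$$
*in the derived category of right $\mathcal O_Y\otimes T_n[\epsilon]$-modules.*

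*Proof.* Put $F_n=\widetilde F\otimes^{\mathbf L}_{\mathcal O^{NC}}(\mathcal O_A\otimes T_n)$. The $\mathfrak m$-adic filtration exhibits $F_n$ as an iterated extension of copies of $F$, so it has bounded coherent cohomology. Put $E_n=\Phi(F_n)$, a complex of right $\mathcal O_Y\otimes T_n$-modules. By the projection formula, $\Phi$ commutes with derived extension of these coefficient algebras. Hence $E_{n+1}\otimes^{\mathbf L}_{T_{n+1}}T_n\cong E_n$.

The map $\tau_{i,n}$ factors through $T_{n+1}$. By the definition of $\mathcal O^{NC}$, the resulting map $\mathcal O^{NC}\to\mathcal O_A\otimes T_n[\epsilon]$ is
$$f\mapsto f+\epsilon\delta_if=f+\epsilon\partial_if.$$
So $F_{n+1}\otimes^{\mathbf L}_{\tau_{i,n}}T_n[\epsilon]$ is the pullback of $F_n[\epsilon]$ by the infinitesimal translation. Applying $\Phi$ gives
$$E_{n+1}\otimes^{\mathbf L}_{\tau_{i,n}}T_n[\epsilon]\cong E_n\otimes_{\mathcal O_Y}\mathcal U_i.\tag{1}$$

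Now put $\Gamma_n=\bigoplus_{\ell\in\mathbb N^r}\mathbf R\Gamma(Y,E_n\otimes L^\ell)$. This is a complex of graded right $S\otimes T_n$-modules with bounded, finitely generated cohomology. It sheafifies to $E_n$, and $\Gamma_{n+1}\otimes^{\mathbf L}_{T_{n+1}}T_n\cong\Gamma_n$.

The ring $S\otimes T_n$ is noetherian and graded-local, with residue field $\mathbb C$. So $\Gamma_n$ has a minimal bounded above resolution $P_n$ by finitely generated graded free modules, unique up to isomorphism. The complex $P_{n+1}\otimes_{T_{n+1}}T_n$ is again minimal, and is therefore isomorphic to $P_n$.

Lifting homogeneous bases successively, we may write $P_n=(P\otimes T_n,d_n)$ with $d_{n+1}$ reducing to $d_n$. The spaces $\operatorname{Hom}_S(P^q,P^{q+1})_0$ are finite-dimensional, so the $d_n$ have a limit $d$ of the required form. Part (a) is the case $n=1$, and part (b) is (1). ∎

## 4. Ranks at generic matrices

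Let $\Lambda_N$ be the commutative power series ring in the entries of $g$ generic $N\times N$ matrices $X_1,\dots,X_g$. Let $\psi_N:T\to M_N(\Lambda_N)$ send $x_i$ to $X_i$. For a matrix $a$ over $T$ put
$$\rho_N(a)=\tfrac1N\operatorname{rank}\psi_N(a),$$
where the rank is taken over the fraction field.

Suppose that $\psi:T\to M_N(R)$ is obtained by substituting matrices without constant term over a commutative power series ring $R$. Then $\psi$ is a specialization of $\psi_N$, so
$$\operatorname{rank}\psi(a)\le N\rho_N(a).\tag{2}$$
Taking zero matrices, or block diagonal matrices, gives
$$\operatorname{rank}(a\bmod\mathfrak m)\le\rho_N(a)\le\rho_{3N}(a).\tag{3}$$

The use of a cyclic division algebra in the next lemma follows the proof of the regularity lemma of Ivanyos, Qiao and Subrahmanyam [IQS]. We will also need its valuation.

**Lemma 4.1.** *For each $N$ there are a finitely generated field $k/\mathbb C$, an automorphism $\sigma$ of $k/\mathbb C$, and an algebra map from $T$ to the skew power series ring $\mathfrak o=k[[b;\sigma]]$, such that every matrix $a$ over $T$ has rank $\rho_N(a)$ over the division ring $\Delta=k((b;\sigma))$.*

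*Proof.* Let $k=\mathbb C(c_{i,j,\nu})$, with independent variables indexed by $1\le i\le g$, $1\le j\le N$ and $\nu\in\mathbb Z/N$. Put $\sigma(c_{i,j,\nu})=c_{i,j,\nu+1}$ and $bc=\sigma(c)b$. Map $T$ to $\mathfrak o$ by
$$x_i\mapsto\sum_{j=1}^Nc_{i,j,0}\,b^j.$$
Index matrix units by $\mathbb Z/N$, and define a ring map $\iota:\Delta\to M_N(k((\beta)))$ by
$$\iota(c)=\sum_\nu\sigma^\nu(c)e_{\nu,\nu},\qquad\iota(b)=\beta\sum_\nu e_{\nu,\nu+1}.$$
The image of $x_i$ is $\sum_{j,\nu}c_{i,j,\nu}\beta^je_{\nu,\nu+j}$. So the composite $T\to M_N(k((\beta)))$ is $\psi_N$ followed by
$$\Lambda_N\to k[[\beta]],\qquad(X_i)_{\nu,\nu+j}\mapsto c_{i,j,\nu}\beta^j.$$
This last map is injective, because the coefficient of $\beta^m$ in the image of a series is its weighted homogeneous component of weight $m$. Hence $\operatorname{rank}\iota(a)=N\rho_N(a)$.

On the other hand, row and column operations over $\Delta$ reduce $a$ to an identity block of size $\operatorname{rank}_\Delta a$ bordered by zeros. Hence $\operatorname{rank}\iota(a)=N\operatorname{rank}_\Delta a$. ∎

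Let $(P,d)$ be as in Proposition 3.1. The part $d^q_\ell$ of $d^q$ in degree $\ell$ is a finite matrix over $T$.

**Lemma 4.2.** *Given $N$, let $k$ be as in Lemma 4.1. There are graded $S\otimes k$-submodules $B^q\subset Z^q\subset P^q\otimes k$ with*
$$\dim_kB^q_\ell=\rho_N(d^{q-1}_\ell),\qquad\dim_kZ^q_\ell=\dim P^q_\ell-\rho_N(d^q_\ell).$$

*Proof.* For a right $\Delta$-subspace $W\subset\Delta^m$, let $\overline W\subset k^m$ be the reduction of $W\cap\mathfrak o^m$ modulo $b$. The ring $\mathfrak o$ is a noncommutative discrete valuation ring, so its finitely generated torsion-free modules are free. Thus $W\cap\mathfrak o^m$ is a direct summand of $\mathfrak o^m$, and $\dim_k\overline W=\dim_\Delta W$.

If a matrix with entries in $\mathbb C$ maps $W$ into $W'$, then it maps $\overline W$ into $\overline{W'}$. So the operation $W\mapsto\overline W$ preserves inclusions and, applied degree by degree, takes graded $S$-submodules to graded $S$-submodules. Apply it to the image of $d^{q-1}$ and the kernel of $d^q$ in $P^q\otimes\Delta$. ∎

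**Lemma 4.3.** *There is an $N$ such that $\rho_{3N}(d^q_\ell)=\rho_N(d^q_\ell)$ for all $q$ and $\ell$.*

*Proof.* We have $\rho_N(d_\ell^{q-1})+\rho_N(d^q_\ell)\le\dim P^q_\ell$. Together with (3), this shows that $\rho_N(d^q_\ell)$ is independent of $N$ whenever $(P,d\bmod\mathfrak m)$ is exact at $P^q$. That covers all but finitely many $q$. It therefore suffices to fix $q$ and prove that the sequence of functions
$$h_j(\ell)=\rho_{3^j}(d^q_\ell)$$
is eventually constant. By (3) it is pointwise nondecreasing. We use a familiar finiteness argument for monomial modules; compare [Mac].

By Lemma 4.2, $h_j$ is the Hilbert function of a submodule of $P^{q+1}\otimes k_j$ for some field $k_j$. Write $P^{q+1}$ as a quotient of a finitely generated graded free $S'$-module $Q$. Take the preimage of this submodule in $Q\otimes k_j$, and then its initial submodule for a monomial order. This gives monomial submodules $I_j\subset Q$ whose Hilbert functions are $h_j$ plus a function independent of $j$.

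Each $Q_\ell$ has finitely many monomial subspaces. By a diagonal argument, along a subsequence each $(I_j)_\ell$ is eventually equal to a fixed subspace $I_\ell$. Then $I=\bigoplus I_\ell$ is a submodule of $Q$. It is finitely generated, so $I\subset I_{j_0}$ for some $j_0$. But $\dim I_\ell=\max_j\dim(I_j)_\ell$ by monotonicity. Hence $h_j=h_{j_0}$ for all $j\ge j_0$. ∎

## 5. Proof of Theorem 3

Fix $N$ as in Lemma 4.3. Let $\Lambda=\Lambda_N$, with maximal ideal $\mathfrak n$ and fraction field $K$. Let $\mathcal E$ be the sheafification of $(P\otimes\Lambda^N,\psi_N(d))$. It is a bounded above complex of vector bundles on $Y_\Lambda$, with closed fibre $\Phi(F)^{\oplus N}$.

All closed points of $Y_\Lambda$ lie in the closed fibre. By Nakayama's lemma, **$\mathcal E$ is perfect, and its Tor-amplitude is contained in that of $\Phi(F)$.** Put
$$M=(P\otimes K^N,\psi_N(d)),\qquad E=M^\sim=\mathcal E_K,\qquad H^q=\mathcal H^q(E).$$

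**Step 1: first-order deformations.** Compose $\psi_N$ with the algebra map
$$T\to M_2(T),\qquad a\mapsto\begin{pmatrix}a&\delta_ia\\0&a\end{pmatrix}.$$
This gives a complex $M_i=P\otimes K^{2N}$ and an exact sequence $0\to M\to M_i\to M\to0$. We claim that after sheafification its connecting morphism $E\to E[1]$ is $u_i\cdot\mathrm{id}_E$.

The sequence is defined over $\Lambda$, where it has a class $\kappa_i\in\operatorname{Ext}^1(\mathcal E,\mathcal E)$. The action of $T$ on $(\Lambda/\mathfrak n^n)^N$ factors through $T_n$. Tensor the isomorphism of Proposition 3.1(b) with this module over $T_n$. It follows that modulo $\mathfrak n^n$ the class $\kappa_i$ is conjugate to $u_i\cdot\mathrm{id}$. It is then equal to $u_i\cdot\mathrm{id}$, since multiplication by $u_i$ is a natural transformation.

The complex $\mathbf R\operatorname{Hom}(\mathcal E,\mathcal E)$ is represented by a bounded complex of finite free $\Lambda$-modules, compatibly with base change. By Krull's intersection theorem, a cocycle that is a coboundary modulo every $\mathfrak n^n$ is a coboundary. So $\kappa_i=u_i\cdot\mathrm{id}$, which proves the claim.

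The triangle $E\to M_i^\sim\to E$ is therefore isomorphic to $E\to E\otimes\mathcal U_i\to E$, by the identity on the outer terms. Taking cohomology sheaves gives an exact sequence
$$0\to H^q\to\mathcal H^q(M_i^\sim)\to H^q\to0\quad\text{with class }u_i\cdot\mathrm{id}_{H^q}.\tag{4}$$

**Step 2: $H^2(Y,\mathcal O_Y)$ acts by zero on each $H^q$.** Fix $i$ and $j$, and define an algebra map $\mu:T\to M_3(T)$ by
$$\mu(x_l)=x_l\cdot1+\delta_i(x_l)e_{12}+\delta_j(x_l)e_{23}.$$
It is defined on power series, because a word of length $n\ge2$ goes to a matrix with entries in $\mathfrak m^{n-2}$. It has the form
$$\mu(a)=\begin{pmatrix}a&\delta_ia&*\\0&a&\delta_ja\\0&0&a\end{pmatrix}.$$
Let $M_{ij}=(P\otimes K^{3N},\psi_N\mu(d))$. This complex has a three-step filtration whose graded pieces are all $M$. The first two steps form $M_i$, and the quotient by the first step is $M_j$.

Let $s$ be a new variable. Conjugating $\psi_N\mu$ by the block matrix $\operatorname{diag}(s^2,s,1)$ gives the substitution
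$$x_l\mapsto X_l\otimes1+s\bigl(\delta_i(x_l)e_{12}+\delta_j(x_l)e_{23}\bigr).$$
These are $3N\times3N$ matrices over $\Lambda[[s]]$ without constant term. By (2) and the choice of $N$,
$$\operatorname{rank}\psi_N\mu(d^q_\ell)\le3N\rho_{3N}(d^q_\ell)=3\operatorname{rank}\psi_N(d^q_\ell).$$
Hence $\dim H^q(M_{ij})_\ell\ge3\dim H^q(M)_\ell$ for all $q$ and $\ell$. The long exact sequences of the filtration give the opposite inequality, and equality forces all their connecting maps to vanish.

So $\mathcal H^q(M_{ij}^\sim)$ has a three-step filtration with graded pieces $H^q$, whose two-step subquotients are the extensions (4) for $i$ and for $j$. Two extensions that fit into such a filtration have zero Yoneda product. Thus
$$(u_i\cup u_j)\cdot\mathrm{id}_{H^q}=0\quad\text{in }\operatorname{Ext}^2(H^q,H^q).$$
The classes $u_i\cup u_j$ span $H^2(Y_K,\mathcal O)$.

**Step 3: proof of (i).** Write $H=H^q$. In the Hodge cohomology of $Y_K$ we have
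$$\operatorname{ch}_c(H)=\pm\tfrac1{c!}\operatorname{tr}\bigl(\operatorname{at}(H)^c\bigr),$$
where $\operatorname{at}(H)$ is the Atiyah class. The trace is linear over $H^*(\mathcal O)$; see [HL, §10.1]. By Step 2, $u\cup\operatorname{ch}_c(H)=0$ for all $c$ and all $u\in H^2(\mathcal O)$.

On an abelian variety $H^2(\Omega^2)=H^2(\mathcal O)\otimes H^0(\Omega^2)$. So $h^2\cup\operatorname{ch}_c(H)=0$ for an ample class $h$. If the support of $H$ had dimension $e\ge2$, this would give $\int h^e\operatorname{ch}_{g-e}(H)=0$. But that number is the degree of the support cycle of $H$, a positive integer. This proves (i).

**Step 4: proof of (ii).** Let $\overline H^q$ be the sheafification of the module $Z^q/B^q$ of Lemma 4.2. It is a coherent sheaf on $Y_k$. For every $\ell$,
$$\dim_KH^q(M)_\ell=N\bigl(\dim P^q_\ell-\rho_N(d^q_\ell)-\rho_N(d^{q-1}_\ell)\bigr)=N\dim_k(Z^q/B^q)_\ell.$$
Hence $\chi(H^q\otimes L^\ell)=N\chi(\overline H^q\otimes L^\ell)$ as polynomials in $\ell$.

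Spread $\overline H^q$ out to a flat family over a complex variety with function field $k$, and let $G^q$ be a closed fibre. Then $\chi(H^q\otimes L^\ell)=N\chi(G^q\otimes L^\ell)$. By (i), this polynomial has degree at most one, so $G^q$ has support of dimension at most one. Both $\chi(H^q\otimes L)$ and $\chi(G^q\otimes L)$ are then affine functions of $c_1(L)$. Since the $L_j$ span $NS(Y)_{\mathbb Q}$, the equality holds for every $L$. ∎

## 6. Proofs of Theorems 1 and 2

### Necessary conditions

Suppose that $F$ extends, and apply Theorem 3.

For $c\le g-2$, the class $\operatorname{ch}_c(\mathcal E)\in H^c(Y,\Omega^c)\otimes\Lambda$ vanishes over $K$ by (i). So it vanishes, and hence $\operatorname{ch}_c(\Phi(F))=0$. Equivalently, $\operatorname{ch}_p(F)=0$ for $p\ge2$.

Euler characteristics are constant in the family $\mathcal E$. So (ii) gives
$$\chi(\Phi(F)\otimes L)=\sum_q(-1)^q\chi(G^q\otimes L)$$
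for every line bundle $L$. Let $[G^q]$ be the class of the effective $1$-cycle of $G^q$. By Riemann–Roch, $\operatorname{ch}_{g-1}(\Phi(F))$ and $\sum(-1)^q[G^q]$ have the same degree on every divisor. Numerical and homological equivalence agree for rational $1$-cycles, and $H^*(Y,\mathbb Z)$ is torsion-free. Therefore
$$c_1(F)^\vee=\sum_q(-1)^{g-1-q}[G^q].\tag{5}$$
This proves the necessity in Theorem 2(2).

Now let $F$ be a torsion sheaf. For every $y\in Y$, the groups $H^q(A,F\otimes\mathcal P_y)$ vanish unless $0\le q\le g-1$. So $\Phi(F)$, and hence $E=\mathcal E_K$, is locally represented by a complex of free modules in degrees $0,\dots,g-1$.

The support $\Sigma$ of $E$ has codimension at least $g-1$ in the smooth variety $Y_K$. So the local cohomology sheaves $\mathcal H^i_\Sigma(\mathcal O)$ vanish for $i<g-1$. Since $E\cong\mathbf R\underline\Gamma_\Sigma E$, it follows that $H^q=0$ for $q\ne g-1$. By (ii), $G^q=0$ for those $q$. Then (5) says that $c_1(F)^\vee=[G^{g-1}]$ is effective. This proves (c)⇒(a) in Theorem 2(1).

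For (b)⇒(c), let $s$ be an NC-divisor. Then $s_{ab}$ is injective, so the cone of $s$ extends the torsion sheaf $\operatorname{coker}s_{ab}$. The first Chern class of this sheaf is the class of $s$.

### NC-divisors from curves

The following construction is essentially that of [PT] and [P]. We include it for completeness.

Let $f:C\to Y$ be the normalization of an irreducible curve, and let $\mathcal P_C$ be the pullback of $\mathcal P$ to $A\times C$. Cover $C$ by two affine open sets $C_0,C_1$. The flat connections on $\mathcal P$ in the direction of $A$ form a torsor over $Y$ under the vector group $H^0(A,\Omega^1)$, namely the universal vector extension. So $\mathcal P_C$ has such a connection $\nabla^a$ over each $A\times C_a$. On the overlap,
$$\nabla^0_i-\nabla^1_i=c_i\in\mathcal O(C_0\cap C_1).$$

Put $\gamma=\exp(\sum c_ix_i)$, so that $\delta_i\gamma=c_i\gamma$. Glue the sheaves $\mathcal P_C\otimes T_n$ on the two charts by $w_0=\gamma w_1$. This gives right $\mathcal O_{A\times C}\otimes T_n$-modules $\mathcal P_n$. Since
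$$(\nabla^0_i-\delta_i)(\gamma w)=\gamma\,(\nabla^1_i-\delta_i)w,$$
the operators $\nabla^a_i-\delta_i$ glue to commuting $\mathcal O_C$-linear operators $D_i$ on $\varprojlim\mathcal P_n$.

Choose a line bundle $\mathcal M$ on $C$ with $H^0(\mathcal M)=H^1(\mathcal M)=0$, and an effective divisor $Z$ of degree at least the genus of $C$. Let $p:A\times C\to A$ be the projection, and consider the restriction maps
$$p_*(\mathcal P_n\otimes\mathcal M(Z))\to p_*(\mathcal P_n\otimes\mathcal M(Z)|_Z).$$
The higher direct images vanish, so both inverse systems satisfy the hypotheses of Lemma 2.2. The maps commute with the $D_i$. We obtain a map $s$ of locally free $\mathcal O^{NC}$-modules of rank $\deg Z$.

The two-term complex $s_{ab}$ computes $\mathbf Rp_*(\mathcal P_C\otimes\mathcal M)$. It is acyclic at $0\in A$, so $s$ is an NC-divisor. Mukai's inversion theorem gives
$$\Phi(\operatorname{coker}s_{ab})\cong(-1_Y)^*f_*\mathcal M\,[1-g].$$
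Hence the class $\xi$ of $s$ satisfies $\xi^\vee=f_*[C]$.

Direct sums give (a)⇒(b) in Theorem 2(1). Allowing also shifts and copies of $\mathcal O^{NC}$ gives the sufficiency in Theorem 2(2). This completes the proof of Theorem 2. ∎

### Proof of Theorem 1

The Matsusaka–Hoyt criterion [Mat], [H] (see also [R]) states that $(A,\theta)$ is a product of Jacobians if and only if $\theta^{g-1}/(g-1)!$ is the class of an effective $1$-cycle. This class is $\theta^\vee$, so Theorem 1 is the case $\xi=\theta$ of Theorem 2(1). ∎

## 7. Proof of Theorem 4

The condition $\operatorname{ch}_2(F)=0$ is necessary by Theorem 2(2). Assume that it holds and that $F$ is slope-stable.

Choose linear coordinates $z_1,z_2$ that are unitary for the flat Kähler metric of the polarization, and take $\partial_i=\partial/\partial z_i$. By Donaldson's theorem [D], $F$ has a Hermite–Einstein metric. Let $\nabla_i$ and $\bar\nabla_i$ be the components of its Chern connection along $\partial/\partial z_i$ and $\partial/\partial\bar z_i$. They act also on $\mathfrak e=C^\infty(A,\operatorname{End}F)$, and $[\nabla_1,\nabla_2]=[\bar\nabla_1,\bar\nabla_2]=0$.

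Put $R_{ij}=[\nabla_i,\bar\nabla_j]\in\mathfrak e$. The Hermite–Einstein equation, the Bianchi identity and Chern–Weil theory give
$$R_{11}+R_{22}=\lambda\in\mathbb C,\qquad\nabla_1R_{2j}=\nabla_2R_{1j},\qquad\int_A\operatorname{tr}(R_{11}R_{22}-R_{12}R_{21})=0.\tag{6}$$

Put $D_i=\nabla_i-\delta_i$. We look for $\alpha_1,\alpha_2\in\mathfrak e\langle\!\langle x\rangle\!\rangle$ without constant term such that the four operators $D_i$ and $\bar\nabla_j+\alpha_j$ on $C^\infty(F)\langle\!\langle x\rangle\!\rangle$ commute. This means
$$R_{ij}+D_i\alpha_j=0\tag{7}$$
and
$$\Omega:=\bar\nabla_1\alpha_2-\bar\nabla_2\alpha_1+[\alpha_1,\alpha_2]=0.\tag{8}$$

**Solving (7).** Put $a_j=\sum_iR_{ij}x_i$. By (6),
$$\nabla_1a_1+\nabla_2a_2=0.\tag{9}$$
We use the following ansatz, modelled on Leznov's potential for the self-dual Yang–Mills equations:
$$\alpha_1=a_1-\nabla_2\eta,\qquad\alpha_2=a_2+\nabla_1\eta,$$
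where $\eta$ has order $\ge2$ and satisfies
$$D_1\eta=-a_2,\qquad D_2\eta=a_1-\lambda x_1.\tag{10}$$
Equations (6) and (9) give $D_1(a_1-\lambda x_1)+D_2a_2=0$. So (10) has a solution of order $\ge 2$ by Lemma 2.1(a). Since $R_{ij}+D_ia_j=\nabla_ia_j$, substitution using (9) shows that every such solution satisfies (7).

**The obstruction to (8) vanishes.** Apply $\int\operatorname{tr}$ coefficientwise to $\Omega$. The terms $\bar\nabla_j\alpha_l$ integrate to zero. The terms of $[\alpha_1,\alpha_2]$ that involve $\eta$ vanish after integration by parts, by (9) and $[\nabla_1,\nabla_2]=0$. Therefore, for every solution of (10),
$$\int\operatorname{tr}\Omega=\int\operatorname{tr}[a_1,a_2]=[x_1,x_2]\int\operatorname{tr}(R_{11}R_{22}-R_{12}R_{21})=0.\tag{11}$$

**Solving (8).** The operator $\Box=\bar\nabla_1\nabla_1+\bar\nabla_2\nabla_2=-\sum\nabla_i^*\nabla_i$ on $\mathfrak e$ is elliptic and self-adjoint. Its kernel consists of the adjoints of the holomorphic endomorphisms of $F$. These are scalars, because $F$ is stable. So the image of $\Box$ is the kernel of $\int\operatorname{tr}$.

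By (7) and the Jacobi identity, $D_i\Omega=0$. If $\Omega\ne0$, then Lemma 2.1(b) shows that its leading term $\Omega_n$ lies in $\mathfrak e\otimes U_n$. Here $n\ge2$, since $\Omega$ has no constant term and $U_1=0$. By (11), there is $\varphi\in\mathfrak e\otimes U_n$ with $\Box\varphi=-\Omega_n$.

By Lemma 2.1(b), $\varphi$ is the leading term of a series killed by $D_1$ and $D_2$. Add that series to $\eta$. This preserves (10) and changes $\Omega$ by $\Box\varphi$ plus terms of order $>n$. So it raises the order of $\Omega$. Iterating gives a solution of (7) and (8).

**The extension.** The operators $\bar\nabla_j+\alpha_j$ define compatible holomorphic structures $\mathcal W_n$ on the smooth bundles $F\otimes T_n$, with $\mathcal W_1=F$. The right action of $T_n$ is holomorphic. The $D_i$ induce holomorphic first-order differential operators $\mathcal W_{n+1}\to\mathcal W_n$, that is, linear maps from jet bundles. By GAGA all these data are algebraic. Lemma 2.2 now gives a locally free $\mathcal O^{NC}$-module that extends $F$.

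**An example with full support.** Let $(A,\theta)$ be a principally polarized surface with $NS(A)=\mathbb Z\theta$. Let $\Theta$ be a theta divisor, put $L=\mathcal O(\Theta)$, and let $Z$ be a set of five points outside $\Theta$. No nonzero section of $L$ vanishes at a point of $Z$, so the Cayley–Bacharach condition holds. The Serre construction [HL, Theorem 5.1.1] gives a vector bundle $F$ in an exact sequence
$$0\to L\to F\to L^2\otimes I_Z\to0.$$
Its second Chern character is $1+4-5=0$.

A destabilizing line subsheaf would have class $m\theta$ with $m\ge2$, and would map nontrivially to $L^2\otimes I_Z$. Then $m=2$, and a numerically trivial line bundle would have a nonzero section vanishing on $Z$. This is impossible. So $F$ is stable, and it extends.

Finally, $H^0(F\otimes\mathcal P_y)\supset H^0(L\otimes\mathcal P_y)\ne0$ for every $y\in Y$. Hence $\Phi(F)$ is supported on all of $Y$. ∎
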